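\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ann}{\mathbb{A}}
\newcommand{\PV}{\mathbb{P}}
\newcommand{\EV}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

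\begin{document}

\title[Brownian Motions on the Disc]{Brownian Motions on the Disc with Arbitrary Reflecting Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reflecting Brownian motions on the closed unit disc, that is, continuous Feller processes which are planar Brownian motions in the interior and spend no time on the circle, are classified. Neither symmetry nor smoothness of the boundary behavior is assumed. These processes correspond homeomorphically to an explicit class of pairs of analytic functions, or equivalently, to two measures on the circle and two real numbers. Each of them is determined by a Wentzell boundary condition in which the tangential derivative is taken with respect to a scale function, and each is a limit of classical Wentzell diffusions. The reversible ones correspond to starlike subdomains of the disc. Up to time change and killing, this solves Wentzell's boundary problem on the disc for all diffusions which leave the boundary immediately.
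\end{abstract}

\maketitle

\section{Introduction}

This paper determines all ways in which a planar Brownian motion can be reflected at the boundary $\TT$ of the unit disc $\DD$ so as to form a continuous Feller process. We show that every such process obeys, in a precise weak sense, the boundary condition
\begin{align}\label{eq:intro}
 \partial_\theta \Big( \frac{\kappa \log (1/|\Phi|)}{\re G} \, \partial_\theta u \Big) = \re H \; \partial_r u + \im H \; \partial_\theta u \qquad \text{on } \TT.
\end{align}
Here $H$ and $G$ are analytic functions on $\DD$ with positive real parts, $\Phi$ is an analytic self-map of $\DD$, and
\begin{align*}
 \kappa \, \frac{z \Phi'(z)}{\Phi(z)} = H(z) \, G(z), \qquad \kappa = H(0) \, G(0) > 0.
\end{align*}
We also show that these functions determine the process, and we find exactly which functions occur. Rigorous statements are given in section~\ref{sec:def}, the main result being Theorem~\ref{theo:main}.

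The task of finding all Markovian continuations of a diffusion at the boundary of its domain was solved in dimension one by Feller~\cite{Feller52}, and It\^o and McKean~\cite{ItoMcKean63} constructed the corresponding paths on the half line. Kostrykin, Potthoff and Schrader~\cite{KPS12} treated continuous Brownian motions on finite metric graphs. Werner added jumps, first on star graphs~\cite{WernerStar} and then on finite graphs~\cite{WernerI, WernerII}. His work is our point of departure. In all of these results the boundary is a finite set, so that the process cannot move continuously along it.

For domains in $\R^d$, Wentzell~\cite{Wentzell59} found a condition which every $\cC^2$-function in the domain of the generator has to satisfy at the boundary, and he settled the rotation invariant case on the disc and the ball. In general, his condition does not give a classification: its coefficients come without any regularity, and the domain need not contain enough smooth functions. Processes with given regular coefficients were constructed by Ikeda~\cite{Ikeda61}, Sato and Ueno~\cite{SatoUeno65}, Bony, Courr\`ege and Priouret~\cite{BCP68}, Takanobu and Watanabe~\cite{TakanobuWatanabe88} and many others. Sato and Ueno, and Motoo~\cite{Motoo67}, reduced the general problem to a Markov process on the boundary, which then remains to be described. For symmetric processes, Fukushima~\cite{Fukushima69} and Posilicano~\cite{Posilicano14} gave a similar reduction to Dirichlet forms on the boundary.

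The closest earlier work is that of Burdzy, Chen, Marshall and Ramanan~\cite{BCMR17}. They construct obliquely reflected Brownian motions in the disc for measurable angles of reflection, and parametrize them by a harmonic stationary density and a rate of rotation; see also~\cite{HLS85}. Our function $H$ is their parameter. They do not consider diffusion along the boundary or the problem of finding all processes. The family which they construct meets ours in the case $\Phi(z) = z$. Singular scale functions were used by Qian, Ying and Zheng~\cite{QYZ22} to describe regular Dirichlet subspaces of symmetric stable processes, and Example~\ref{ex:exotic} below is of the kind found there. To our knowledge, no explicit classification without assumptions of symmetry or smoothness was available for the disc.

\subsection{Classification of Brownian Motions}
The analytic functions in~\eqref{eq:intro} encode four parameters $(\nu, \varphi, b, c)$.

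The probability measure $\nu$ on $\TT$ tells where the excursions into the interior start in equilibrium. It replaces the edge weights of a star graph, and its Poisson integral $\re H$ is proportional to the stationary density. The probability measure $\varphi$ on $\TT$ is a \emph{scale}: there is a homeomorphic change of the angular coordinate which makes the angle a local martingale, and $2\pi\varphi$ is its derivative along $\TT$. The Poisson integral of $\varphi$ is $\re G$. The number $b = \im G(0)$ is the mean drift of the angle. Finally, $c = \Phi'(0)$ regulates the amount of diffusion along the boundary.

Both measures have full support, and $\varphi$ has no atoms. Both may be singular, and $\nu$ may be purely atomic. The only relation between them is
\begin{align}\label{eq:twoweight}
 \operatorname*{ess\,sup}_{\xi \in \TT} \iint \frac{\1_{[x,y]}(\xi)}{|x-y|} \, \nu(dx) \, \varphi(dy) < \infty,
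\end{align}
where $[x,y]$ is the shorter arc between $x$ and $y$. The number $b$ is arbitrary, and $c$ ranges over an interval $(0, c_{\max}]$.

We derive this in section~\ref{sec:char} without using any smooth function in the domain of the generator. Since crossing paths in the plane have to meet, the scale function is monotone, and the relevant functions $u$ of the domain are Lipschitz continuous with respect to it. Stationarity then gives a formula for the quadratic variation which $u(X)$ collects on the boundary. The boundary condition follows from the fact that quadratic variations are non-negative.

\subsection{Construction Approach}
For smooth data, the processes are classical (section~\ref{sec:smooth}). General data are smoothed by the dilation $z \mapsto \rho z$, which preserves all constraints. The main task in section~\ref{sec:general} is to exclude that the approximating processes travel along the boundary at exploding speed. We first do this for $\nu$-most starting points, and then use paths from these points as barriers for all others.

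\subsection{Applications and Scope}
In section~\ref{sec:appl}, we identify the reversible processes, discuss oblique reflection, and show that stickiness and killing arise only through the usual transformations. We do not treat processes with jumps, or processes which can remain on the boundary for a whole interval of time. The method is specific to dimension two.

\section{Definitions and Fundamental Properties}\label{sec:def}

\subsection{Markov Processes}
For a Feller process $X$ on $\cD$, we denote by $\PV_z$, $(T_t)$, $(U_\lambda)$ and $(\Theta_t)$ its laws, semigroup, resolvent and shifts, and by $A$ its generator on $\cC(\cD)$, with domain $\sD(A)$. The norm $\|\cdot\|$ is the supremum norm. Processes with the same semigroup are identified.

We write $X^n \to X$ if $\|T^n_t f - T_t f\| \to 0$ locally uniformly in $t$ for every $f \in \cC(\cD)$. This is equivalent to strong convergence of the resolvents, and it implies that $\PV^n_{z_n} \to \PV_z$ weakly on the Skorokhod space whenever $z_n \to z$, see~\cite[Theorem~19.25]{Kallenberg02}. We call a family of processes \emph{uniformly continuous} if
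\begin{align}\label{eq:UC}
 \forall \e > 0: \quad \lim_{t \downarrow 0} \, \sup_{n, z} \, \PV^n_z \Big( \sup_{s \leq t} |X_s - z| > \e \Big) = 0.
\end{align}
Every convergent sequence, and in particular a single Feller process, has this property. Indeed, applying the semigroups to polynomials of degree two shows that $\EV^n_z |X_s - z|^2 \to 0$ as $s \downarrow 0$, uniformly in $n$ and $z$, and the strong Markov property at the exit time from a ball gives~\eqref{eq:UC}.

\subsection{Boundary Data}
We write $z = r e^{i\theta}$, use subscripts $r, \theta$ for partial derivatives, and denote area measure by $d^2z$ and integration along the circle of radius $r$ by $\oint_r$. For a probability measure $\mu$ on $\TT$, set
\begin{align*}
 S_\mu(z) := \int \frac{y+z}{y-z} \, \mu(dy), \qquad P(z,y) := \re \frac{y+z}{y-z}.
\end{align*}
By Herglotz's theorem, the $S_\mu$ are exactly the analytic functions on $\DD$ with positive real part and value $1$ at the origin.

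\begin{definition}\label{def:data}
A pair $(H, \Phi)$ of analytic functions on $\DD$ is \emph{admissible} if
\begin{enumerate}
 \item $H = S_\nu - ib$ for some $b \in \R$ and a probability measure $\nu$ with support $\TT$;
 \item $|\Phi| < 1$, $\Phi(0) = 0$, $\Phi'(0) > 0$, and $\Phi$ has no other zero;
 \item with $\kappa := 1 + b^2$, the function $G := \kappa z \Phi' / (H \Phi)$ equals $S_\varphi + ib$ for a probability measure $\varphi$ with support $\TT$ and without atoms.
\end{enumerate}
\end{definition}

Such a pair is determined by $\nu$, $\varphi$, $b$ and $c := \Phi'(0)$. The following description of the possible values is proved in Appendix~\ref{app:data}.

\begin{lemma}\label{lem:data}
Let $\nu$, $\varphi$ be probability measures with support $\TT$, let $\varphi$ have no atoms, and let $b \in \R$. They belong to an admissible pair if and only if~\eqref{eq:twoweight} holds. In this case, the possible values of $c$ form an interval $(0, c_{\max}]$.
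\end{lemma}

With an admissible pair we associate $h := \re H$, $\hat h := \im H$ and
\begin{align}\label{eq:a sigma}
 a := \kappa \log \frac{1}{|\Phi|}, \qquad \sigma := \theta + b \log r + \im \int_0^z \frac{G(w) - G(0)}{w} \, dw.
\end{align}
Multivalued functions such as $\sigma$ are regarded as functions of $(r, \theta) \in (0,1] \times \R$, and they are evaluated along a path by means of a continuous choice of its argument. We have $\sigma_\theta + i r \sigma_r = G$. The last term in~\eqref{eq:a sigma} is the Poisson integral of the continuous periodic function with mean zero and derivative $2\pi\varphi - d\theta$. Thus $\sigma$ extends continuously to $r = 1$, where $d\sigma = 2\pi\varphi$, and it is strictly increasing on every circle.

For a smooth function $w$, we use the differential form
\begin{align*}
 \omega_w := h \, {\star dw} + \hat h \, dw, \qquad \text{where } {\star dw} := r w_r \, d\theta - r^{-1} w_\theta \, dr.
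\end{align*}
The Cauchy--Riemann equations for $H$ give
\begin{align}\label{eq:forms}
 d\omega_w = h \, \Delta w \, d^2z, \qquad dw \wedge \omega_w = h \, |\nabla w|^2 \, d^2z, \qquad \omega_{\chi(w)} = \chi'(w) \, \omega_w.
\end{align}
If $w = \re F$ with $F$ analytic, then $\omega_w = \im (H \, dF)$. In particular,
\begin{align}\label{eq:da}
 \omega_\sigma = - \re \big( H G \, dz / z \big) = da.
\end{align}

Let $\cH$ be the space of all $u \in \cC(\cD) \cap \cC^\infty(\DD)$ for which $\Delta u$ has compact support in $\DD$.

\begin{definition}\label{def:BC}
A function $u \in \cH$ satisfies the \emph{boundary condition} $(H, \Phi)$ if, on some annulus $\{\rho < |z| < 1\}$, the quotient $u_\theta / \sigma_\theta$ is bounded and $\omega_u$ has a single-valued primitive $u^\sharp$ with
\begin{align}\label{eq:BC}
 \lim_{r \uparrow 1} \int_0^{2\pi} \big| a \, u_\theta - u^\sharp \, \sigma_\theta \big| (r e^{i\theta}) \, d\theta = 0.
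\end{align}
\end{definition}

In short, $a \, du/d\sigma = u^\sharp$ on $\TT$. If everything is smooth up to $\TT$ and $\sigma_\theta > 0$ there, differentiation of this identity gives~\eqref{eq:intro}.

\subsection{Brownian Motions on the Disc}

\begin{definition}\label{def:BM}
A \emph{reflecting Brownian motion} is a conservative Feller process $X$ on $\cD$ with continuous paths such that
\begin{enumerate}
 \item started in $\DD$ and stopped on hitting $\TT$, it is a standard planar Brownian motion stopped on hitting $\TT$;
 \item $\int_0^\infty \1_\TT(X_t) \, dt = 0$ holds $\PV_z$-a.s.\ for all $z \in \cD$.
\end{enumerate}
\end{definition}

We set $\sD_0 := \sD(A) \cap \cH$. Our main result is the following.

\begin{theorem}\label{theo:main}
There is a bijection $X \mapsto (H, \Phi)$ from the reflecting Brownian motions onto the admissible pairs, with these properties:
\begin{enumerate}
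 \item The unique invariant distribution of $X$ is $\pi^{-1} h \, d^2z$, and $\sigma(X)$ is a local martingale under $\PV_z$ for all $z \neq 0$.
 \item $\sD_0$ is the set of all $u \in \cH$ which satisfy the boundary condition $(H, \Phi)$. On this set $A = \frac{1}{2} \Delta$, and it determines $X$.
 \item $X^n \to X$ if and only if $(H_n, \Phi_n) \to (H, \Phi)$ locally uniformly in $\DD$.
 \item For $0 < \rho < 1$, the pair $\big( H(\rho \, \cdot), \Phi(\rho \, \cdot) \big)$ belongs to a classical diffusion with a Wentzell boundary condition~\eqref{eq:intro} with real analytic coefficients. These diffusions converge to $X$ as $\rho \uparrow 1$.
\end{enumerate}
\end{theorem}

\subsection{Radial Part and Invariant Distribution}
Let $X$ be a reflecting Brownian motion, and put $\tau_\rho := \inf \{ t \geq 0 : |X_t| \leq \rho \}$.

By stopping alternately on a compact subset of $\DD$ and on $\TT$, we get from Definition~\ref{def:BM}(i) that $\cC^2_c(\DD) \subseteq \sD(A)$, and that $Au = \frac{1}{2} \Delta u$ holds weakly in $\DD$ for all $u \in \sD(A)$. In the same way, if $w$ is $\cC^2$ in $\DD$ and $w(X)$ is a continuous semimartingale with finite variation part $V$, then
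\begin{align}\label{eq:local}
 \1_\DD(X) \, dV = \tfrac{1}{2} \Delta w(X) \, dt, \qquad \1_\DD(X) \, d\langle w(X) \rangle = |\nabla w|^2(X) \, dt.
\end{align}
A constant is called \emph{universal} if it does not depend on $X$.

\begin{lemma}\label{lem:radial}
\leavevmode
\begin{enumerate}
 \item $|X|$ is the two-dimensional Bessel process reflected at $1$. More precisely, $R := |X|^2$ satisfies $R_t = R_0 + M_t + 2t - 2L_t$, where $M$ is a martingale with $d\langle M \rangle = 4R \, dt$ and $L$ is a continuous additive functional which grows only on $\TT$.
 \item $X$ has a unique invariant distribution $m$, and there are universal constants $C, c_0 > 0$ with $\|T_t f - m(f)\| \leq C e^{-c_0 t} \|f\|$ for all bounded Borel functions $f$.
 \item $m = \pi^{-1} h \, d^2z$, where $h = \re S_\nu$ for a probability measure $\nu$ with support $\TT$. For bounded Borel functions $f$,
 \begin{align}\label{eq:revuz}
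  \EV_m \int_0^t f(X_s) \, dL_s = t \int f \, d\nu.
 \end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $k_\e$ be smooth and convex, with $k_\e = 0$ on $[0, \e]$ and $k_\e' = 1$ on $[2\e, 1]$. As $k_\e(1 - |z|^2)$ lies in $\cC^2_c(\DD)$,
\begin{align*}
 k_\e(1 - R_t) = k_\e(1 - R_0) - M^\e_t - 2 \int_0^t k_\e'(1 - R_s) \, ds + 2 L^\e_t
\end{align*}
holds with a martingale $M^\e$ and $L^\e_t := \int_0^t R_s \, k_\e''(1 - R_s) \, ds$. By~\eqref{eq:local} and Definition~\ref{def:BM}(ii), $M^\e$ converges in $L^2$ as $\e \downarrow 0$, uniformly on bounded time intervals. Hence so does $L^\e$, and we obtain the stated equation. It is the equation of the reflected squared Bessel process, whose solution is unique in law. The Feller property was not used here.

(ii) By (i), $\PV_z(\tau_{1/4} \leq 1)$ has a universal positive lower bound. The transition density of Brownian motion killed on $\TT$ is bounded below on $\{|z| \leq 1/4\}$ for times in $[1,2]$. So $T_2$ satisfies Doeblin's condition with universal constants.

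(iii) We have $m(\TT) = 0$, and $m(\Delta w) = 0$ for $w \in \cC^\infty_c(\DD)$. By Weyl's lemma, $m$ has a harmonic density $h/\pi$, and $h(0) = 1$. Thus $h = \re S_\nu$. For continuous $f$, formula~\eqref{eq:revuz} follows from $L^\e \to L$, because $h(re^{i\theta}) \, d\theta / 2\pi$ tends weakly to $\nu$. It extends to Borel functions.

Suppose that $\nu(I) = 0$ for an open arc $I$. Under $\PV_m$, the first visit to $\TT$ takes place in $I$ with positive probability. By~\eqref{eq:revuz}, $L$ then stays constant until $X$ hits $\TT \setminus I$. During this time, $1 - R$ is a non-negative supermartingale started at zero, so it vanishes. This contradicts Definition~\ref{def:BM}(ii).
\end{proof}

By (ii), the operator
\begin{align*}
 Zf := \int_0^\infty \big( T_t f - m(f) \big) \, dt
\end{align*}
on $\cC(\cD)$ is bounded by a universal constant. It satisfies $AZf = m(f) - f$, and $ZAu = m(u) - u$ for $u \in \sD(A)$. In particular,
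\begin{align}\label{eq:D0}
 \sD_0 = \{ Zf + \text{const} : f \in \cC^\infty_c(\DD), \ m(f) = 0 \}.
\end{align}

\begin{lemma}\label{lem:Z}
For every $\e > 0$ there is a universal $\rho < 1$ with the following property. For $f \in \cC(\cD)$ with $\|f\| \leq 1$, there is a smooth function $\tilde f$, depending only on $f$, $\e$ and $m$ and supported in $\{|z| \leq \rho\}$, such that
\begin{align*}
 m(\tilde f) = 0, \quad \|\tilde f\| \leq 3, \quad m \big( |f - m(f) - \tilde f| \big) \leq \e, \quad \|Zf - Z\tilde f\| \leq \e.
\end{align*}
Consequently, $\sD_0$ is dense in $\cC(\cD)$ and determines $X$.
\end{lemma}

\begin{proof}
Cut off $f - m(f)$ between the radii $1 - 2\delta$ and $1 - \delta$, mollify, and restore the mean zero by adding a multiple of order $\delta$ of a fixed radial bump function. The remainder $f - m(f) - \tilde f$ is bounded by $5$, and by $C\delta$ on $\{|z| \leq 1 - 2\delta\}$. So for every $t > 0$,
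\begin{align*}
 \|Zf - Z\tilde f\| \leq C \delta t + 5 \sup_z \EV_z \int_0^t \1_{\{|X_s| > 1 - 2\delta\}} \, ds + C e^{-c_0 t}.
\end{align*}
The middle term involves only the reflected Bessel process and tends to zero with $\delta$. Choose first $t$, then $\delta$.

Density of $\sD_0$ now follows from that of $\sD(A)$. By~\eqref{eq:D0}, the set $\Delta \sD_0$ determines $m$, and then $\sD_0$ determines every $Z \tilde f$. Hence it determines $Z$, and thus $A$.
\end{proof}

\section{Characterization of Reflecting Brownian Motions}\label{sec:char}

In this section, $X$ is an arbitrary reflecting Brownian motion. We construct its pair $(H, \Phi)$ and prove parts (i) and (ii) of Theorem~\ref{theo:main}.

\subsection{Angle Functions}
Started at $z \neq 0$, the process never hits the origin. Let $(\vartheta_t, t \geq 0)$ be its continuous argument, and let $\Ann_\rho := \{ \rho \leq |z| \leq 1 \}$ for $0 < \rho < 1$.

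\begin{lemma}\label{lem:winding}
The variable $\sup_{t \leq \tau_\rho} |\vartheta_t - \vartheta_0|$ has exponential tails, uniformly over starting points in $\Ann_\rho$ and over any uniformly continuous family of reflecting Brownian motions.
\end{lemma}

\begin{proof}
Let $S_1 < S_2 < \cdots$ be the successive times at which $X$ has moved by the distance $\rho/2$. Before $\tau_\rho$, each such step changes $\vartheta$ by less than $1$. By~\eqref{eq:UC}, there is $\beta < 1$ with $\EV_z (e^{-S_1}) \leq \beta$ for all $z$. Thus
\begin{align*}
 \PV_z(S_k \leq \tau_\rho) \leq \PV_z(\tau_\rho > \delta k) + e^{\delta k} \beta^k.
\end{align*}
For small $\delta > 0$, both terms decay exponentially in $k$.
\end{proof}

\begin{definition}
An \emph{angle function} on $\Ann_\rho$ is a continuous function $v$ on $[\rho, 1] \times \R$ with $v(r, \theta + 2\pi) = v(r, \theta) + 2\pi$, which is harmonic in $z$ for $\rho < r < 1$, and for which $v(X_{t \wedge \tau_\rho})$ is a local martingale for every starting point in $\Ann_\rho$.
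\end{definition}

By Lemma~\ref{lem:winding}, this local martingale is bounded in every $L^p$, $p < \infty$.

We will use twice that two paths in a closed rectangle intersect if their endpoints alternate on its boundary. The next argument is a probabilistic form of the level set argument behind the Rad\'o--Kneser--Choquet theorem, see~\cite{Duren04}.

\begin{lemma}\label{lem:monotone}
If an angle function $v$ on $\Ann_\rho$ is non-decreasing in $\theta$ for $r = \rho$, then it is non-decreasing in $\theta$ for every $r \in [\rho, 1]$.
\end{lemma}

\begin{proof}
Suppose that $\theta_1 < \theta_2$ and $v(1, \theta_1) > s > v(1, \theta_2)$. Start $X$ at $(1, \theta_1)$. By optional stopping, $v(X)$ stays above $s$ up to $\tau_\rho$ with positive probability. So some path in $\{v > s\}$ joins $(1, \theta_1)$ to a point $(\rho, \theta_1')$. Likewise, some path in $\{v < s\}$ joins $(1, \theta_2)$ to a point $(\rho, \theta_2')$. The hypothesis gives $\theta_1' > \theta_2'$. Hence the two paths intersect, which is impossible.

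This proves the claim for $r = 1$. For the other radii, apply the minimum principle to the single-valued harmonic functions $v(r, \theta + t) - v(r, \theta)$, $t > 0$.
\end{proof}

\subsection{The Scale Function}

\begin{lemma}\label{lem:scale}
There are a unique $b \in \R$ and a unique function $\sigma$ which is an angle function on every $\Ann_\rho$, such that $\sigma - \theta - b \log r$ extends to a harmonic function on $\DD$ vanishing at $0$.
\end{lemma}

\begin{proof}
Let $\tau := \tau_{1/4}$ and $v(r, \theta) := \theta + \EV_z(\vartheta_\tau - \vartheta_0)$. For $|z| > 1/4$, the path functional $\vartheta_\tau - \vartheta_0$ is $\PV_z$-a.s.\ continuous, since $X$ enters $\{|z| < 1/4\}$ immediately after $\tau$. By weak continuity of $z \mapsto \PV_z$ and Lemma~\ref{lem:winding}, $v$ is continuous for $1/4 < r \leq 1$. By the strong Markov property, $v$ is harmonic for $1/4 < r < 1$ and $v(X_{t \wedge \tau})$ is a martingale.

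Let $\eta$ be a smooth radial function with $\eta = 0$ for $r \leq 1/3$ and $\eta = 1$ for $r \geq 1/2$. For $r > 0$, set
\begin{align*}
 s_0 := \eta v + (1 - \eta) \theta, \qquad s_1 := (1 - \eta) \log r, \qquad f_j := \tfrac{1}{2} \Delta s_j.
\end{align*}
The $f_j$ are single-valued, smooth and supported in $\{1/3 \leq r \leq 1/2\}$, and $s_j(X_t) - \int_0^t f_j(X_s) \, ds$ are local martingales. The distributional Laplacian of $s_1$ on $\DD$ is $2\pi\delta_0 + 2f_1$. Testing it against $h$ gives $m(f_1) = -1$. Therefore
\begin{align}\label{eq:sigma}
 b := m(f_0), \qquad \sigma := s_0 + b s_1 + Z(f_0 + b f_1) + \text{const}
\end{align}
have the required properties.

The difference $w$ of two solutions is single-valued and bounded on one side, so the local martingale $w(X)$ converges a.s. By Lemma~\ref{lem:radial}, $X$ visits every open subset of $\DD$ at arbitrarily large times. Thus $w$ is constant, and hence zero.
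\end{proof}

The function $G := \sigma_\theta + i r \sigma_r$ is analytic on $\DD$ with $G(0) = 1 + ib$. So $\sigma$ increases on small circles, and by Lemma~\ref{lem:monotone} on all circles. It follows that $G = S_\varphi + ib$, where $2\pi\varphi = d\sigma$ on $\TT$. As $\sigma$ is continuous, $\varphi$ has no atoms. We now define
\begin{align*}
 H := S_\nu - ib.
\end{align*}
This choice of the imaginary part makes $H(0)G(0) = \kappa$ real, so that the form $\omega_\sigma = -\re(HG \, dz/z)$ has period zero.

\begin{lemma}\label{lem:lipschitz}
Let $u \in \sD_0$ with $Au = 0$ on $\Ann_\rho$. Then on every circle in $\Ann_\rho$, including $\TT$,
\begin{align*}
 |du| \leq C_u \, d\sigma, \qquad \text{where } C_u := \frac{2}{1 - \rho} \, \max_{|z| = \rho} |u_\theta|.
\end{align*}
Moreover, $\varphi$ has support $\TT$.
\end{lemma}

\begin{proof}
Harnack's inequality gives $\sigma_\theta \geq (1 - \rho)/2$ for $r = \rho$. So Lemma~\ref{lem:monotone} applies to the angle functions $\sigma \pm u/C$ for every $C > C_u$. If $\varphi$ vanished on an arc, all $u \in \sD_0$ would be constant there, which contradicts Lemma~\ref{lem:Z}.
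\end{proof}

\subsection{Quadratic Variation on the Boundary}
Stationarity enters through the following identity.

\begin{lemma}\label{lem:balance}
Let $w \in \cC(\cD) \cap \cC^2(\DD)$. Suppose that $w(X)$ is a semimartingale under $\PV_m$ whose finite variation part $V$ has integrable variation on $[0,1]$. Then
\begin{align*}
 \lim_{r \uparrow 1} \oint_r \omega_w = -2\pi \, \EV_m \int_0^1 \1_\TT(X) \, dV.
\end{align*}
\end{lemma}

\begin{proof}
The local martingale part is dominated on $[0,1]$ by an integrable variable, so stationarity gives $\EV_m(V_1) = 0$. By~\eqref{eq:local}, $h \Delta w$ is integrable and
\begin{align*}
 2\pi \, \EV_m \int_0^1 \1_\DD(X) \, dV = \int_\DD h \, \Delta w \, d^2z.
\end{align*}
By~\eqref{eq:forms} and Stokes' theorem, the right-hand side equals $\lim_{r \uparrow 1} \oint_r \omega_w$.
\end{proof}

If $v$ is an angle function or an element of $\sD_0$, we define a measure on $\TT$ by
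\begin{align*}
 \gamma_v(B) := \pi \, \EV_m \int_0^1 \1_B(X) \, d\langle v(X) \rangle, \qquad B \subseteq \TT.
\end{align*}
For an angle function on $\Ann_\rho$ and $\rho < r < 1$, we have by~\eqref{eq:local}
\begin{align}\label{eq:finite}
 \gamma_v(\TT) + \int_{r < |z| < 1} h \, |\nabla v|^2 \, d^2z = \pi \, \EV_m \int_0^1 \1_{\Ann_r}(X) \, d\langle v(X) \rangle < \infty.
\end{align}
Indeed, the number of passages from $\Ann_r$ to the circle of radius $\rho$ which begin before time $1$ has finite mean, and by Lemma~\ref{lem:winding} the expected contribution of one passage is bounded.

\begin{lemma}\label{lem:energy}
Let $v$ be an angle function on $\Ann_\rho$ such that $v_\theta > 0$ for $\rho < r < 1$, $v$ is strictly increasing on $\TT$, and $\omega_v$ has period zero. Then $\omega_v$ has a unique primitive $v^\sharp$ with
\begin{align}\label{eq:normalization}
 \oint_r v^\sharp \, dv = \gamma_v(\TT) + \int_{r < |z| < 1} h \, |\nabla v|^2 \, d^2z, \qquad \rho < r < 1.
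\end{align}
It is strictly positive. Define periodic functions $p_r$ by $v^\sharp = p_r(v)$ on the circle of radius $r$. Then $p_r$ decreases to a function $p$ as $r \uparrow 1$, and $\gamma_v = p(v) \, dv$ on $\TT$.
\end{lemma}

\begin{proof}
Begin with any primitive $v^\sharp$. In the coordinates $(r, s)$ with $s = v$, the second identity in~\eqref{eq:forms} reads
\begin{align*}
 \frac{\partial}{\partial r} \, p_r(s) = - \frac{r h |\nabla v|^2}{v_\theta} < 0.
\end{align*}
Thus $\int_0^{2\pi} (p_r - p_{r'}) \, ds = \int_{r < |z| < r'} h |\nabla v|^2 \, d^2z$ for $r < r'$. By~\eqref{eq:finite}, $p_r$ decreases to an integrable function $p$.

Let $\chi$ be smooth and $2\pi$-periodic. Let $\eta$ be a smooth radial function which equals $1$ near $\TT$ and vanishes near $\{|z| \leq \rho\}$. By It\^o's formula and~\eqref{eq:finite}, Lemma~\ref{lem:balance} applies to $w = \eta \, \chi(v)$, with $dV = \frac{1}{2} \chi''(v(X)) \, d\langle v(X) \rangle$ on $\{X \in \TT\}$. For $r$ close to $1$,
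\begin{align*}
 \oint_r \omega_w = \oint_r \chi'(v) \, dv^\sharp = - \int_0^{2\pi} \chi''(s) \, p_r(s) \, ds.
\end{align*}
Hence $\int \chi''(v) \, d\gamma_v = \int_0^{2\pi} \chi'' p \, ds$ for all such $\chi$. As $v$ induces a homeomorphism of $\TT$ onto $\R / 2\pi\Z$, the measure $\gamma_v - p(v) \, dv$ is a constant multiple of $dv$. Adding this constant to $v^\sharp$, we achieve $\gamma_v = p(v) \, dv$ and~\eqref{eq:normalization}. Then $p \geq 0$ a.e. Since the $p_r$ are continuous and strictly decreasing in $r$, they are strictly positive.
\end{proof}

We apply this to $v = \sigma$ and set $a := \sigma^\sharp$. The function $a$ is positive on $\DD \setminus \{0\}$, and $da = -\re(HG \, dz/z)$. So $a + \kappa \log r$ extends harmonically to $\DD$. There is therefore a unique analytic function $\Phi$ with $\Phi'(0) > 0$ and $a = \kappa \log(1/|\Phi|)$. It satisfies $|\Phi| < 1$ and $\kappa z \Phi' / \Phi = HG$.

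Thus $(H, \Phi)$ is admissible, our notation agrees with~\eqref{eq:a sigma}, and Theorem~\ref{theo:main}(i) holds. We call $(H, \Phi)$ the \emph{data} of $X$.

\subsection{The Boundary Condition}
We say that a bounded continuous function $f$ on an annulus $\{\rho < |z| < 1\}$ has the \emph{trace} $\bar f \in L^\infty(\varphi)$ if for every $\delta > 0$ there is $w \in \cC(\cD)$ with
\begin{align*}
 \limsup_{r \uparrow 1} \oint_r |f - w| \, d\sigma < \delta, \qquad \oint_1 |\bar f - w| \, d\sigma < \delta.
\end{align*}
As $w$ may be truncated, traces respect sums and products. As the measures $d\sigma$ on the circles converge weakly, we have $\oint_r f \, d\sigma \to \oint_1 \bar f \, d\sigma$ and $\oint_r |f| \, d\sigma \to \oint_1 |\bar f| \, d\sigma$.

\begin{lemma}\label{lem:necessity}
Every $u \in \sD_0$ satisfies the boundary condition $(H, \Phi)$. With $g := du/d\sigma$ on $\TT$, we have $\gamma_u = g^2 \gamma_\sigma$.
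\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lipschitz}, $g$ exists and is bounded, and $u_\theta / \sigma_\theta$ is bounded near $\TT$. This quotient has the trace $g$. To see this, note that $u$ differs from the Poisson integral of $u|_\TT$ by a function which is harmonic near $\TT$ and vanishes on $\TT$. By Schwarz reflection, the $\theta$-derivative of that function tends to zero uniformly. Hence, for $w \in \cC(\cD)$,
\begin{align*}
 \int_0^{2\pi} |u_\theta - w \sigma_\theta| \, d\theta \leq \iint P(re^{i\theta}, y) \, |g(y) - w(re^{i\theta})| \, d\theta \, \varphi(dy) + o(1).
\end{align*}
The right-hand side tends to $\oint_1 |g - w| \, d\sigma$, which can be made arbitrarily small.

Near $\TT$, the period of $\omega_u$ is $\int h \Delta u \, d^2z = 2\pi \, m(Au) = 0$. Let $u^\sharp$ be any primitive. For small $|\e|$, the angle function $v_\e := \sigma + \e u$ satisfies $dv_\e \geq \frac{1}{2} d\sigma$ on the circles near $\TT$ and on $\TT$. So Lemma~\ref{lem:energy} applies to it, and
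\begin{align*}
 v_\e^\sharp = a + \e u^\sharp + k(\e)
\end{align*}
with a constant $k(\e)$. In the notation of that lemma, $v_\e^\sharp$ is bounded near $\TT$ and has the trace $p(v_\e)$: take $w = \tilde p(v_\e)$ near $\TT$, with $\tilde p$ continuous, periodic and close to $p$ in $L^1$. Consequently, $a$ and $u^\sharp$ are bounded near $\TT$ and have traces $\bar a$ and $\psi$, and
\begin{align}\label{eq:quadratic}
 \gamma_{\sigma + \e u} = \big( \bar a + \e \psi + k(\e) \big) (1 + \e g) \, d\sigma \qquad \text{for small } |\e|.
\end{align}

The left-hand side is a polynomial of degree at most two in $\e$, with constant term $\gamma_\sigma = \bar a \, d\sigma$ and quadratic term $\e^2 \gamma_u$. Lemma~\ref{lem:balance} for $w = u^2$ gives
\begin{align*}
 \gamma_u(\TT) = - \lim_{r \uparrow 1} \oint_r u \, du^\sharp = \lim_{r \uparrow 1} \oint_r u^\sharp \, du = \oint_1 \psi g \, d\sigma.
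\end{align*}
Comparing total masses in~\eqref{eq:quadratic} and using $\oint_1 g \, d\sigma = 0$, we see that $k(\e)$ is a constant multiple of $\e$. After adding a constant to $u^\sharp$, we have $k(\e) = 0$.

Now both sides of~\eqref{eq:quadratic} are polynomials in $\e$, so they agree for all $\e \in \R$. The left-hand side is always a non-negative measure. Thus, at $\varphi$-almost every point, the polynomial $(\bar a + \e \psi)(1 + \e g)$ is non-negative for all rational $\e$. Its discriminant
\begin{align*}
 (\psi + \bar a g)^2 - 4 \bar a \psi g = (\psi - \bar a g)^2
\end{align*}
therefore cannot be positive, and $\psi = \bar a g$. So $a u_\theta / \sigma_\theta - u^\sharp$ has trace zero, which is~\eqref{eq:BC}. The quadratic terms in~\eqref{eq:quadratic} give $\gamma_u = \bar a g^2 \, d\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}(ii)]
Let $u \in \cH$ satisfy the boundary condition. Since $\omega_u$ has period zero, $m(\Delta u) = 0$. By~\eqref{eq:D0}, there is $u_1 \in \sD_0$ with $\Delta u_1 = \Delta u$. The function $w := u - u_1$ is harmonic on $\DD$, and by Lemma~\ref{lem:necessity} it satisfies the boundary condition. Using~\eqref{eq:forms} and $a > 0$, we get for $r$ close to $1$
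\begin{align*}
 \int_{|z| < r} h \, |\nabla w|^2 \, d^2z = \oint_r w \, dw^\sharp = - \oint_r w^\sharp \, dw \leq \int_0^{2\pi} \big( a w_\theta - w^\sharp \sigma_\theta \big) \frac{w_\theta}{\sigma_\theta} \, d\theta.
\end{align*}
The right-hand side tends to zero as $r \uparrow 1$. Thus $w$ is constant and $u \in \sD_0$. Lemmas~\ref{lem:Z} and~\ref{lem:necessity} give the remaining assertions.
\end{proof}

In particular, the map $X \mapsto (H, \Phi)$ is injective.

\section{Construction for Smooth Data}\label{sec:smooth}

We use the following classical result, see~\cite{SatoUeno65, BCP68} for the semigroup and~\cite[Section~IV.7]{IkedaWatanabe89} for the martingale problem. Let $\alpha, \beta, h$ be smooth functions on $\TT$ with $h > 0$, and with either $\alpha > 0$ or $\alpha \equiv 0$. Set $\cL w := \alpha w_{\theta\theta} + \beta w_\theta - h w_r$. Then the closure of $\frac{1}{2} \Delta$ on $\{ u \in \cC^2(\cD) : \cL u = 0 \}$ generates a reflecting Brownian motion. For all $w \in \cC^2(\cD)$, the process
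\begin{align}\label{eq:classical}
 w(X_t) - \frac{1}{2} \int_0^t \Delta w(X_s) \, ds - \int_0^t \frac{\cL w}{h}(X_s) \, dL_s
\end{align}
is a martingale. The choice $w = |z|^2$ shows that $L$ is normalized as in Lemma~\ref{lem:radial}.

\begin{lemma}\label{lem:smooth}
Let $(H, \Phi)$ be admissible, with $H$, $\Phi$, $G$ analytic near $\cD$ and $\re H, \re G > 0$ on $\TT$. Suppose that $|\Phi| < 1$ on $\TT$, or that $\Phi(z) = z$. Then the diffusion with boundary operator
\begin{align*}
 \cL u = (\alpha u_\theta)_\theta - \hat h u_\theta - h u_r, \qquad \alpha := a / \sigma_\theta,
\end{align*}
has the data $(H, \Phi)$.
\end{lemma}

\begin{proof}
If $\cL u = 0$, then $\int h \Delta u \, d^2z = \oint_1 \omega_u = \oint_1 d(\alpha u_\theta) = 0$. These functions form a core, so $\pi^{-1} h \, d^2z$ is the invariant distribution. By~\eqref{eq:da}, $\cL \sigma = 0$. Thus~\eqref{eq:classical}, applied locally, shows that $\sigma$ is the function of Lemma~\ref{lem:scale}. This identifies $b$, $G$ and $H$.

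Finally, $\cL(\sigma^2) = 2 \alpha \sigma_\theta^2$. By~\eqref{eq:revuz} with $\nu = h \, d\theta / 2\pi$, we obtain $\gamma_\sigma = \alpha \sigma_\theta^2 \, d\theta = a \, d\sigma$. So $a$ is the primitive of $\omega_\sigma$ singled out by~\eqref{eq:normalization}.
\end{proof}

If $(H, \Phi)$ is any admissible pair and $0 < \rho < 1$, the dilated pair $\big( H(\rho \, \cdot), \Phi(\rho \, \cdot) \big)$ has the associated function $G(\rho \, \cdot)$. It is therefore admissible and satisfies the hypotheses of Lemma~\ref{lem:smooth}.

\section{Construction for General Data}\label{sec:general}

Throughout this section, $X^n$ are reflecting Brownian motions with data $(H_n, \Phi_n)$, and the objects belonging to $X^n$ carry the index $n$.

\subsection{Convergence of the Data}

\begin{lemma}\label{lem:closed}
If $X^n \to X$ for a reflecting Brownian motion $X$ with data $(H, \Phi)$, then $(H_n, \Phi_n) \to (H, \Phi)$ locally uniformly.
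\end{lemma}

\begin{proof}
By Lemma~\ref{lem:radial}(ii), $m_n \to m$ weakly and $Z_n \to Z$ strongly. In particular, $h_n \to h$ locally uniformly. Consider the proof of Lemma~\ref{lem:scale}. Weak convergence of the laws and Lemma~\ref{lem:winding} give $v_n \to v$ pointwise and locally boundedly for $1/4 < r < 1$. These functions are harmonic, so all derivatives converge locally uniformly. By~\eqref{eq:sigma}, $b_n \to b$, and $\sigma_n \to \sigma$ locally uniformly for $0 < r < 1$. Hence $G_n \to G$ and $H_n \to H$.

It remains to control the additive constant in $a_n$. With $\tau = \tau_{1/4}$, let
\begin{align*}
 q(z) := \EV_z \big( \sigma(X_\tau)^2 \big) - \sigma(z)^2 = \EV_z \langle \sigma(X) \rangle_\tau.
\end{align*}
This function is single-valued and, by the argument used for $v$, continuous for $1/4 < r \leq 1$. The function $q + \sigma^2$ is harmonic, so $\Delta q = -2 |\nabla \sigma|^2$, and $q(X) + \langle \sigma(X) \rangle$ is a martingale up to $\tau$. Lemma~\ref{lem:balance} for $w = \eta q$, with $\eta$ as in Lemma~\ref{lem:scale}, gives $\lim_{r \uparrow 1} \oint_r \omega_q = 2 \gamma_\sigma(\TT)$. By~\eqref{eq:forms} and~\eqref{eq:normalization},
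\begin{align*}
 \oint_{1/2} \omega_q = 2 \oint_{1/2} a \, d\sigma.
\end{align*}
As before, $q_n \to q$ locally uniformly for $1/4 < r < 1$, together with all derivatives. Thus $\oint_{1/2} a_n \, d\sigma_n \to \oint_{1/2} a \, d\sigma$. Since $da_n \to da$, it follows that $a_n \to a$, and so $\Phi_n \to \Phi$.
\end{proof}

\subsection{Uniform Continuity}

\begin{lemma}\label{lem:UC}
If $(H_n, \Phi_n)$ converges locally uniformly to an admissible pair $(H, \Phi)$, then the family $(X^n)$ is uniformly continuous.
\end{lemma}

\begin{proof}
We have $G_n \to G$, and thus $\nu_n \to \nu$ and $\varphi_n \to \varphi$ weakly. As $\varphi$ has no atoms, the distribution functions of $\varphi_n$ converge uniformly. Hence
\begin{align}\label{eq:sigma conv}
 \sigma_n \to \sigma \quad \text{uniformly on every } \Ann_\rho.
\end{align}
The maps $\Sigma_n(z) := |z|^2 e^{i \sigma_n(z)}$ therefore converge uniformly on $\cD$ to $|z|^2 e^{i\sigma(z)}$. This limit is a homeomorphism of $\cD$, because $\varphi$ has full support. In what follows, $C$ does not depend on $n$ or $t$.

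\emph{Step 1: an estimate in equilibrium.} By~\eqref{eq:normalization} with $r = 1/2$ and by $|z| \, |\nabla \sigma_n| = |G_n|$,
\begin{align*}
 \pi \, \EV^n_{m_n} \int_0^t R \, d\langle \sigma_n(X) \rangle \leq t \, \Big( \int_{|z| < 1/2} h_n |G_n|^2 \, d^2z + \oint_{1/2} a_n \, d\sigma_n \Big) \leq C t.
\end{align*}
Write $\Sigma_n(X) = \Sigma_n(X_0) + N + V$, with a local martingale $N$ and a process $V$ of finite variation. By It\^o's formula, Lemma~\ref{lem:radial}(i) and the Kunita--Watanabe inequality, both $d\langle N, \overline N \rangle$ and $|dV|$ are bounded by a constant multiple of $dt + dL + R \, d\langle \sigma_n(X) \rangle$. Let
\begin{align*}
 O_t := \sup_{s \leq t} |\Sigma_n(X_s) - \Sigma_n(X_0)|.
\end{align*}
As $O_t \leq 2$, we have $O_t^2 \leq 2 \sup_{s \leq t} |N_s|^2 + 4 \int_0^t |dV|$. Doob's inequality gives $\EV^n_{m_n} (O_t^2) \leq Ct$.

\emph{Step 2: most boundary points.} The function $\ell(t) := \sup_z \EV_z(L_t)$ is universal and tends to zero with $t$. By additivity of $L$ and~\eqref{eq:revuz}, $\EV^n_{m_n}(L_t^2) \leq 2 t \ell(t)$. Using~\eqref{eq:revuz} again, the strong Markov property and the Cauchy--Schwarz inequality, we obtain
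\begin{align}\label{eq:most}
 \int \EV^n_y(O_t) \, \nu_n(dy) = \frac{1}{t} \, \EV^n_{m_n} \int_0^t O_t \circ \Theta_s \, dL_s \leq \frac{2}{t} \, \EV^n_{m_n} (L_t \, O_{2t}) \leq C \sqrt{\ell(t)}.
\end{align}
Fix $\e \in (0, 1/10)$. There is $\delta > 0$ such that for all large $n$, every arc of length $\e$ has $\nu_n$-measure at least $\delta$, and $|z - z'| \geq \e/2$ implies $|\Sigma_n(z) - \Sigma_n(z')| \geq \delta$. Here we used that $\nu$ has full support. By~\eqref{eq:most}, there is $t > 0$ such that for all large $n$, every open arc of length $\e$ contains a point $y$ with
\begin{align*}
 \PV^n_y \Big( \sup_{s \leq t} |X_s - y| \geq \e/2 \Big) \leq \e.
\end{align*}
Call such points \emph{good}. By Lemma~\ref{lem:radial}(i), we can choose $\rho \in (1 - \e, 1)$, independently of $n$, with $\PV^n_y(\tau_\rho > t) \leq \e$ for $y \in \TT$. From a good point $y$, the process then stays within distance $\e/2$ of $y$ up to $\tau_\rho$ with probability at least $1 - 2\e$.

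\emph{Step 3: all points.} Let $x = e^{i\theta_0}$, and let $n$ be large. Consider the rectangle $Q := \{ \rho \leq r \leq 1, \ |\theta - \theta_0| \leq 3\e \}$. For $z \in Q$, let $f(z)$ be the $\PV^n_z$-probability of hitting one of the two radial sides of $Q$ before $\tau_\rho$. Choose good points $y_\pm$ whose arguments satisfy $\e < \pm(\theta - \theta_0) < 2\e$. Then $f(y_\pm) \leq 2\e$.

Stopped on the radial sides and at $\tau_\rho$, the process $f(X)$ is a right continuous martingale, since it is the optional projection of an indicator variable. Started at $y_\pm$, it exceeds $8\e$ with probability at most $1/4$. As $1/4 + 2\e < 1$, there are paths $\Gamma_\pm$ from $y_\pm$ to the circle of radius $\rho$ which stay within distance $\e/2$ of $y_\pm$ and on which $f \leq 8\e$. Every path in $Q$ from $x$ to a radial side meets the compact set $\Gamma_+ \cup \Gamma_-$. The strong Markov property gives $f(x) \leq 8\e$.

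Choose $t' > 0$, independently of $n$ and $x$, with $\PV^n_x(\tau_\rho \leq t') \leq \e$. With probability at least $1 - 9\e$, the process started at $x$ stays up to time $t'$ in $Q$, which has diameter at most $7\e$. From an interior point, the process is a Brownian motion until it hits $\TT$. So for some $t'' > 0$ and all large $n$,
\begin{align*}
 \sup_z \PV^n_z \Big( \sup_{s \leq t''} |X_s - z| > 8\e \Big) \leq 10 \e.
\end{align*}
Each of the finitely many remaining processes is uniformly continuous by itself.
\end{proof}

\subsection{Passage to the Limit}

\begin{lemma}\label{lem:limit}
If $(H_n, \Phi_n)$ converges locally uniformly to an admissible pair $(H, \Phi)$, then $X^n$ converges to a reflecting Brownian motion with data $(H, \Phi)$.
\end{lemma}

\begin{proof}
We first show that the functions $Z_n f$, for all $n$ and all $f \in \cC(\cD)$ with $\|f\| \leq 1$, form a relatively compact subset of $\cC(\cD)$. By Lemma~\ref{lem:Z}, it suffices to consider $u = Z_n \tilde f$ with $\tilde f$ supported in a fixed disc $\{|z| \leq \rho\}$. These functions are uniformly bounded and harmonic for $\rho < |z| < 1$. Lemma~\ref{lem:lipschitz}, applied at the radius $(1 + \rho)/2$, gives $|du| \leq C \, d\sigma_n$ on $\TT$ with $C$ depending only on $\rho$. By~\eqref{eq:sigma conv}, the boundary values are equicontinuous. As $u$ is the sum of their Poisson integral and the Green potential of $\tilde f$, the claim follows.

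We have $U^n_\lambda f = Z_n(f - \lambda U^n_\lambda f) + m_n(f)/\lambda$. By a diagonal argument and the resolvent equation, every subsequence thus has a further subsequence along which $U^n_\lambda$ converges strongly, for all $\lambda > 0$, to a conservative Markovian resolvent $U_\lambda$. By Lemma~\ref{lem:UC},
\begin{align*}
 \lim_{\lambda \to \infty} \sup_n \|\lambda U^n_\lambda f - f\| = 0, \qquad f \in \cC(\cD).
\end{align*}
So $(U_\lambda)$ is the resolvent of a Feller process $X$, and $X^n \to X$ along this subsequence.

The continuous paths form a closed subset of the Skorokhod space, so $X$ is continuous. Its generator equals $\frac{1}{2} \Delta$ on $\cC^2_c(\DD)$, which gives Definition~\ref{def:BM}(i). Its radial part is the reflected Bessel process, which gives Definition~\ref{def:BM}(ii). By Lemma~\ref{lem:closed}, $X$ has the data $(H, \Phi)$. Since the data determine the process, the whole sequence converges.
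\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Injectivity, (i) and (ii) were shown in section~\ref{sec:char}. Given an admissible pair, apply Lemma~\ref{lem:smooth} to its dilations and then Lemma~\ref{lem:limit}. This gives surjectivity and (iv). Part (iii) follows from Lemmas~\ref{lem:closed} and~\ref{lem:limit}.
\end{proof}

\section{Special Cases, Stickiness and Killing}\label{sec:appl}

\subsection{Reversible Brownian Motions}

\begin{corollary}\label{cor:reversible}
A reflecting Brownian motion is reversible if and only if $H \equiv 1$. The corresponding functions $\Phi$ are exactly the conformal maps of $\DD$ onto subdomains of $\DD$ which are starlike about $0$, with $\Phi(0) = 0$ and $\Phi'(0) > 0$, whose boundary argument is strictly increasing.
\end{corollary}

\begin{proof}
If $A$ is $m$-symmetric, then $h \Delta u = \Delta(hu)$ for all $u \in \cC^\infty_c(\DD)$, so $h \equiv 1$. Suppose therefore that $H = 1 - ib$, so that ${\star du} = \omega_u + b \, du$. For $u, w \in \sD_0$ and $r$ close to $1$, Green's formula gives
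\begin{align*}
 \int_\DD (w \Delta u - u \Delta w) \, d^2z = \oint_r (w^\sharp \, du - u^\sharp \, dw) + 2b \oint_r w \, du.
\end{align*}
By the boundary condition, the right-hand side tends to $2b \oint_1 w \, du$. As $\sD_0$ is dense in $\cC(\cD)$, this vanishes for all $u, w$ only if $b = 0$. Conversely, if $b = 0$, then $Z$ is symmetric by~\eqref{eq:D0} and Lemma~\ref{lem:Z}, and hence so is $A$.

For $H \equiv 1$, we have $G = z\Phi'/\Phi$ and $\sigma = \arg \Phi$. The condition $\re G > 0$ is the classical criterion for starlikeness~\cite[Section~2.5]{Duren83}. Atoms of $\varphi$ are excluded automatically, because
\begin{align}\label{eq:starlike}
 \Phi(z) = c \, z \, \exp \Big( -2 \int \log(1 - z \bar y) \, \varphi(dy) \Big)
\end{align}
is bounded.
\end{proof}

\subsection{Oblique Reflection}
For $\Phi(z) = z$, we have $G = \kappa / H$. By Lemma~\ref{lem:smooth}, the pair $\big( H(\rho \, \cdot), z \big)$ belongs to the classical Brownian motion with oblique reflection. If $(H, z)$ is admissible, its process is the limit of these as $\rho \uparrow 1$, by Theorem~\ref{theo:main}(iii). Such limits are the obliquely reflected Brownian motions of~\cite{BCMR17}. One might expect them to be the only processes without quadratic variation on the boundary. This is not so.

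\begin{example}\label{ex:exotic}
Let $O \subseteq \TT$ be open and dense, with logarithmic capacity $e^{-E} < 1$. Exhaust $O$ by an increasing sequence of finite unions $K_n$ of closed arcs, with equilibrium measures $\mu_n$ and energies $E_n \downarrow E$. For $n < k$, the logarithmic energy of $\mu_n - \mu_k$ is $E_n - E_k$. So $\mu_n$ converges to a probability measure $\varphi$ of energy $E$, whose logarithmic potential is at most $E$ in $\DD$. Each $\mu_n$ dominates normalized arc length on $K_n$, so $\varphi$ has full support.

Thus $H \equiv 1$ and~\eqref{eq:starlike} with $c = e^{-2E}$ form an admissible pair. The function $a + \log r$ is twice the difference between $E$ and the potential of $\varphi$. Since $\varphi$ has energy $E$, we get $\gamma_\sigma(\TT) = \lim_{r \uparrow 1} \oint_r a \, d\sigma = 0$. By Lemma~\ref{lem:necessity}, $\gamma_u = 0$ for all $u \in \sD_0$. The process is reversible with respect to the uniform distribution. But as $c < 1$, it is not the normally reflected Brownian motion.
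\end{example}

\subsection{Stickiness and Killing}

\begin{theorem}\label{theo:sticky}
Let $Y$ be a Feller process on $\cD$ which is continuous up to its lifetime $\zeta \leq \infty$ and satisfies Definition~\ref{def:BM}(i). Suppose that from every point of $\TT$, it enters $\DD$ immediately a.s. Then there is a unique reflecting Brownian motion $X$ from which $Y$ arises by a time change with the inverse of $t + B_t$, followed by killing at the rate $dK$, where $B$ and $K$ are continuous additive functionals which grow only on $\TT$.
\end{theorem}

\begin{proof}
We first remove the killing. The continuous functions $f_t := 1 - T_t 1$ satisfy $f_{t+s} = f_t + T_t f_s$, and $\|f_t\| \to 0$ as $t \downarrow 0$. By Dynkin's theorem on W-functions~\cite[Chapter~6]{Dynkin65}, there is a continuous additive functional $K$ with $\EV_z(K_t) = f_t(z)$, and $K_t$ is the $L^2(\PV_z)$-limit of $K^n_t := n \int_0^t f_{1/n}(Y_s) \, ds$, uniformly in $z$. It is the compensator of $\1_{\{t \geq \zeta\}}$, and so it grows only on $\TT$.

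We have $\EV_z(K^n_t) \leq \|f_{t + 1/n}\|$. By Khas'minskii's lemma, each exponential moment of $K_t$ and $K^n_t$ is bounded uniformly in $z$ and large $n$. Thus $\1_{\{t < \zeta\}} e^{K_t}$ is a martingale. Used as a density, it defines a conservative continuous Markov process $Y'$, from which $Y$ arises by killing at the rate $dK$. This process is Feller, because $\EV_z \big( f(Y_t) \, e^{K^n_t}; t < \zeta \big)$ is continuous in $z$ and converges uniformly for $f \in \cC(\cD)$. It inherits the other hypotheses from $Y$.

Next, we remove the time spent on the boundary. The functional $C_t := \int_0^t \1_\DD(Y'_s) \, ds$ is strictly increasing. Choose non-zero radial functions $\eta_n \in \cC_c(\DD)$ with $0 \leq \eta_n \uparrow \1_\DD$. Each function $\EV_z \int_0^1 \eta_n(Y'_s) \, ds$ is continuous and positive, hence bounded below. So the Feynman--Kac semigroup of $Y'$ with potential $\lambda \eta_n$ decays exponentially in norm, and $C_\infty = \infty$. The process $X := Y' \circ C^{-1}$ is continuous and strongly Markovian and satisfies (i) and (ii) of Definition~\ref{def:BM}. For $f \in \cC(\cD)$, the function
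\begin{align*}
 z \mapsto \EV_z \int_0^\infty \exp \Big( -\lambda \int_0^t \eta_n(Y'_s) \, ds \Big) (\eta_n f)(Y'_t) \, dt
\end{align*}
is continuous, and it does not change if $Y'$ is replaced by $X$. It differs from the resolvent $U_\lambda f$ of $X$ by at most $2 \|f\| \, \EV_z \int_0^\infty e^{-\lambda t} (1 - \eta_n)(X_t) \, dt$. By Lemma~\ref{lem:radial}(i), this tends to zero uniformly. So $U_\lambda$ preserves $\cC(\cD)$, and $X$ is a reflecting Brownian motion.

The processes $X$ and $Y'$ have the same hitting distributions. By the Blumenthal--Getoor--McKean theorem~\cite[Section~V.5]{BlumenthalGetoor68}, $Y'$ is the time change of $X$ by the inverse of a strictly increasing continuous additive functional. Both are Brownian motions in $\DD$, so this functional has the form $t + B_t$. Finally, in any representation of the stated kind, $K$ is the compensator of $\1_{\{t \geq \zeta\}}$, and $X$ is $Y'$ with its boundary time removed. This gives uniqueness.
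\end{proof}

\appendix

\section{On Admissible Data}\label{app:data}

\begin{proof}[Proof of Lemma~\ref{lem:data}]
With $H = S_\nu - ib$ and $G = S_\varphi + ib$, the only candidates are
\begin{align*}
 \Phi(z) = c \, z \, \exp \Big( \frac{1}{\kappa} \int_0^z \frac{H(w) G(w) - \kappa}{w} \, dw \Big), \qquad c > 0.
\end{align*}
So we have to show that the real part of this integral is bounded above if and only if~\eqref{eq:twoweight} holds. We have $HG - \kappa = S_\nu S_\varphi - 1 + ib (S_\nu - S_\varphi)$. The last term makes a bounded contribution, since $\im \int_0^z (S_\mu - 1) \, dw/w = -2 \int \arg(1 - z \bar y) \, \mu(dy)$.

Write $S_x$ for $S_{\delta_x}$. For $x = e^{is}$ and $y = e^{i(s + \delta)}$ with $0 < \delta \leq \pi$, a direct computation gives
\begin{align*}
 S_x S_y - 1 = i \cot \frac{\delta}{2} \, (S_y - S_x) = \cot \frac{\delta}{2} \; z \frac{d}{dz} \int_s^{s + \delta} S_{e^{it}}(z) \, dt.
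\end{align*}
The measure $\nu \otimes \varphi$ does not charge the diagonal. Let $\delta(x,y)$ be the length of $[x,y]$, and set
\begin{align*}
 k(\xi) := \iint \1_{[x,y]}(\xi) \, \cot \frac{\delta(x,y)}{2} \, \nu(dx) \, \varphi(dy).
\end{align*}
This function is non-negative, and it is integrable because $\delta \cot(\delta/2) \leq 2$. Integration of the above identity yields
\begin{align*}
 \re \int_0^z \frac{S_\nu S_\varphi - 1}{w} \, dw = \int_0^{2\pi} \big( P(z, e^{it}) - 1 \big) \, k(e^{it}) \, dt.
\end{align*}
This is bounded above if and only if $k \in L^\infty(\TT)$. As $\cot(\delta(x,y)/2) - 2/|x-y|$ is bounded, the latter is equivalent to~\eqref{eq:twoweight}.
\end{proof}

\end{document}
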